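\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}

\title{Hilbert Irreducibility for rational curves on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every finite cover of a K3 surface over an algebraically closed field $k$ of characteristic zero remains irreducible above infinitely many rational curves. As an application, every such surface has the Hilbert Property over $k(t)$ and over all other function fields over $k$.
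\end{abstract}
\maketitle

\section{Introduction}

A variety has the \emph{Hilbert Property} if its rational points do not form a thin set. Corvaja and Zannier \cite{CZ} proposed that, for simply connected varieties, this should follow from Zariski density. K3 surfaces are the first test beyond rational varieties:

\begin{question}\label{Q1}
Does every K3 surface over a number field acquire the Hilbert Property over a finite extension?
\end{question}

Its geometric counterpart concerns rational curves:

\begin{question}\label{Q2}
Let $X$ be a K3 surface over an algebraically closed field $k$ of characteristic $0$. Does $X$ have the Hilbert Property over $k(t)$?
\end{question}

Even the Zariski density of $X(k(t))$ is a deep statement, as it says that $X$ contains infinitely many rational curves. It was proved by Chen, Gounelas and Liedtke \cite{CGL}, after work of Bogomolov--Tschinkel \cite{BT}, Bogomolov--Hassett--Tschinkel \cite{BHT} and Li--Liedtke \cite{LL}. These theorems leave open the possibility that all rational curves on $X$ lift to one and the same double cover.

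The known cases of the two questions rely on extra structure. Question~\ref{Q1} has a positive answer for surfaces with two genus $1$ fibrations \cite{CZ,Dem,GCM} and, by a recent result quoted in \cite[\S1]{Xu}, for surfaces with an automorphism of positive entropy. The closest result to ours is due to Demeio and Gvirtz-Chen \cite[\S3.2]{DGC}. They answer Question~\ref{Q2} for surfaces with several genus $1$ fibrations, provided the complement of the common vertical curves is simply connected. A surface of Picard number $1$ has neither fibrations nor automorphisms of infinite order.

We answer Question~\ref{Q2} for all K3 surfaces.

\begin{theorem}\label{Thm:HP}
Let $X$ be a K3 surface over an algebraically closed field $k$ of characteristic $0$, and let $F/k$ be a finitely generated transcendental extension. Then $X(F)$ is not thin in $X_F$.
\end{theorem}

This is a consequence of a Lefschetz theorem for rational curves.

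\begin{theorem}\label{Thm:curves}
Let $X$ be as above and let $\varphi:Y\to X$ be a cover. There are infinitely many rational curves $C\subset X$ for which $\varphi^{-1}(C)$ is irreducible.
\end{theorem}

We find the missing symmetries in positive characteristic. Call $\theta\in\NS(X)_\R$ \emph{totally irrational} if it is nef, $\theta^2=0$, and $\theta\cdot e\ne0$ for all non-zero $e\in\NS(X)$.

\begin{theorem}\label{Thm:orbit}
Let $X$ be a K3 surface with a totally irrational class, over an algebraically closed field of characteristic $p=0$ or $p\ge5$. Let finitely many covers of $X$ of degree $\geq2$ be given, all of degree $<p$ if $p>0$. Then the $\Aut(X)$-orbit of any rational curve contains infinitely many curves that lift to none of these covers.
\end{theorem}

Every K3 surface has reductions to which Theorem~\ref{Thm:orbit} applies; we deduce this from theorems of Tayou, Charles and Tankeev. A curve found on the reduction is then placed in a rigid tree of rational curves, which deforms to characteristic $0$. Lifting rigid stable maps is the method of \cite{BHT,LL}, developed into \emph{regeneration} in \cite{CGL}. We need two refinements of it: the given curve must be the birational image of a component, and the reduction must be allowed to be unirational. Both refinements, like Theorem~\ref{Thm:orbit}, come from a bound on tangencies along orbits (Proposition~\ref{Prop:transversal}).

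The proof gives no control over the fields of definition of the curves, so it does not address Question~\ref{Q1}. It would be interesting to know what remains true for non-constant K3 surfaces over $k(t)$.

We prove Theorem~\ref{Thm:orbit} in \S\ref{Sec:aut} and select the reductions in \S\ref{Sec:red}. The trees are constructed and lifted in \S\ref{Sec:lift}. Theorems~\ref{Thm:HP} and~\ref{Thm:curves} follow in \S\ref{Sec:main}.

\section{Notation and terminology}

A \emph{cover} is a finite, surjective, generically \'etale morphism of integral varieties. A subset of $X(F)$ is \emph{thin} if it lies in the union of a proper closed subset and finitely many sets $\varphi(Y(F))$, where $\varphi:Y\to X$ is a cover of degree $\ge2$. One may take the varieties $Y$ normal. An integral curve $C\subset X$ \emph{lifts} to $Y$ if its normalisation map factors through $Y$.

K3 surfaces are projective, and $\rho$ is the geometric Picard number. We write $H$ for an ample class and set $d=H^2$. For $w\in H^\perp$ put $|w|=\sqrt{-w^2}$, and for a curve $S$ put $n(S)=H\cdot S/d$. A \emph{root} is a class $r\in\NS(X)$ with $r^2=-2$; it is \emph{positive} if $r\cdot H>0$. An \emph{attracting class} is a nef eigenvector of an automorphism, with eigenvalue $>1$. Attracting and totally irrational classes are always scaled so that $\theta\cdot H=d$.

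We use the following facts on K3 surfaces over an algebraically closed field of characteristic $0$ or $p\ge5$. A general reference is \cite{Huy}.
\begin{enumerate}[label=(K\arabic*)]
\item $X$ is simply connected, $\operatorname{Pic}X=\NS(X)$ is torsion-free, and $H^0(X,\Omega_X)=0$.
\item The nef cone is a fundamental chamber for the group generated by the reflections in smooth rational curves, and every root is an integral combination of such curves. The image of $\Aut(X)$ has finite index in the stabiliser of the nef cone in $O(\NS(X))$ \cite{LM}.
\item Every effective divisor is linearly equivalent to a sum of rational curves \cite{BHT,LL}.
\item If $\rho\ge3$ and $X$ contains a smooth rational curve, then such curves span a dense subcone of the effective cone \cite{Kov}.
\item If $X$ is uniruled, then $\rho=22$. If $\rho=22$, the discriminant group of $\NS(X)$ is $(\Z/p)^{2\sigma}$ with $\sigma\le10$ \cite{Art,Shi}.
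\end{enumerate}

\section{Automorphisms and covers}\label{Sec:aut}

In this section $X$ is as in Theorem~\ref{Thm:orbit}, and $R\subset X$ is a rational curve.

\subsection{Periodic classes and periodic divisors}

\begin{lemma}\label{Lem:limit}
Every totally irrational class $\theta$ is a limit of attracting classes. No non-zero element of $\NS(X)$ has finite orbit under $\Aut(X)$.
\end{lemma}

\begin{proof}
The arithmetic group $O^+(\NS(X))$ acts with finite covolume on the hyperbolic space $\mathbb H=\{x:x^2=1,\ x\cdot H>0\}$, and its cusps are rational. The geodesic ray from $H/\sqrt d$ to $\theta$ therefore returns infinitely often to a compact subset of the quotient. The ray lies in the nef cone. By (K2), it contains points tending to $\theta$ at bounded distance from the $\Aut(X)$-orbit of $H/\sqrt d$. So $\theta$ is in the limit set of $\Aut(X)$.

For a non-elementary discrete group, fixed points of hyperbolic elements are dense in the limit set. For an elementary one, each limit point is fixed by a hyperbolic or a parabolic element, and the latter would make $\theta$ rational. This proves the first claim.

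Choose $\gamma_i\in\Aut(X)$ such that $n(\gamma_iH)\to\infty$ and $\gamma_iH/n(\gamma_iH)\to\theta$. If $e$ has finite orbit, then $e\cdot\gamma_iH$ is bounded. Hence $e\cdot\theta=0$, and $e=0$.
\end{proof}

Let $\pi:P\to X$ be the $\P^1$-bundle of tangent lines, so that $\pi_*\cO(m)=S^m\Omega_X$. The normalisation $\nu:\P^1\to X$ of a rational curve $S$ has a tangent lift $\hat\nu:\P^1\to P$, with image $\hat S$. If $\Delta$ is the divisor of zeros of $\mathrm d\nu$, then
\[
\hat\nu^*\cO(1)=\Omega_{\P^1}(-\Delta).
\]
The degree of $\Delta$ is constant along an orbit of $\Aut(X)$.

\begin{lemma}\label{Lem:dense}
The curves $\hat S$, for $S$ in the orbit of $R$, are Zariski dense in $P$.
\end{lemma}

\begin{proof}
The orbit is infinite by Lemma~\ref{Lem:limit}. If it is not dense, some prime divisor $Z\subset P$ has finite orbit. Write $\cO(Z)=\cO(m)\otimes\pi^*L$. Then $L$ has finite orbit and is thus trivial. So $Z$ is defined by a section $s\in H^0(X,S^m\Omega_X)$ with $m\ge1$.

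Over $k(X)$, the section $s$ is an irreducible binary form. It is therefore a separable irreducible form of some degree $m'$ in the $p^e$-th powers of the variables, with $e=0$ and $m'=m$ in characteristic $0$. That is, $s$ is a section of the subbundle $S^{m'}E$, where $E$ is the $e$-th Frobenius pullback of $\Omega_X$. Note that $\det E$ is trivial.

If $m'\ge2$, the discriminant of $s$ is a non-zero constant. The zeros of $s$ then form a connected \'etale cover of $X$ of degree $m'$, contradicting (K1).

If $m'=1$, then $s$ is a section of $E$ with finitely many zeros. Suppose that $e>0$, and let $\nabla$ be the canonical connection of the Frobenius pullback $E$. We have $s\wedge\nabla s\in H^0(X,\Omega_X)=0$. Hence $\nabla s=s\otimes\eta$ for a $1$-form $\eta$ that is regular outside a finite set, and so $\eta=0$. By Cartier descent, $s$ comes from the $(e-1)$-st Frobenius pullback. Repeating this yields a non-zero $1$-form on $X$, again contradicting (K1).
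\end{proof}

\subsection{Tangencies along an orbit}

Let $B\subset X$ be a reduced curve and $S\not\subset B$ a rational curve with normalisation $\nu$. Write $\nu^*B=\sum_z e_z[z]$, and set
\[
N_B(S)=\sum_z\max(e_z-1,0).
\]
We call $z$ a \emph{simple point} if $e_z=1$. At a simple point $\nu$ is an immersion, $B$ is smooth, and the two are transversal. The other points contribute at most $2N_B(S)$ to $S\cdot B$.

\begin{proposition}\label{Prop:transversal}
Let $\theta$ be an attracting class and $B$ a reduced curve. The orbit of $R$ contains a sequence of distinct curves $S_i\not\subset B$ such that
\[
n(S_i)\to\infty,\qquad [S_i]/n(S_i)\to\theta,\qquad N_B(S_i)/n(S_i)\to0.
\]
\end{proposition}

We count tangencies with an auxiliary symmetric differential, a device familiar from value distribution theory \cite{McQ,Yam}.

\begin{proof}
Let $g\in\Aut(X)$ satisfy $g\theta=\lambda\theta$ with $\lambda>1$, and let $\theta^-$ be the attracting class of $g^{-1}$. Implied constants below depend only on $X$, $H$, $g$ and $B$.

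If $b$ is a local equation of $B$, then $\mathrm db$ defines a section of $\cO(1)\otimes\pi^*\cO(B)$ on $\pi^{-1}(B)$. Its zero scheme $\Sigma$ is a curve and a local complete intersection in $P$. Let $I$ be its ideal. The order of $\hat\nu^*I$ at $z$ is at least $e_z-1-\ord_z\Delta$. Hence
\begin{equation}\label{Eq:contact}
N_B(S)\le\deg\Delta+\sum_z\ord_z\hat\nu^*I.
\end{equation}

Fix a multiple $h$ of $H$ for which $\cO(1)\otimes\pi^*h$ is ample. For $j\ge1$ put $L_j=g^jh$ and $M_j=\cO(1)\otimes\pi^*L_j$. The bundles $M_j$ are translates of one another, so $h^0(M_j^N)\sim c_0N^3$ with $c_0>0$ independent of $j$. Their degrees on the components of $\Sigma$ are $O(\lambda^j)$. The sheaf $I^a/I^{a+1}$ is filtered by the line bundles $\cO(-i)\otimes\pi^*\cO(-aB)$ on $\Sigma$, for $0\le i\le a$. It follows that
\[
h^0(P,M_j^N\otimes\cO_P/I^r)=O\bigl(r^2(r+N\lambda^j)\bigr).
\]
Thus there is $c_1>0$ such that, for each $j$, we can find $N$ and $r\ge c_1\lambda^{-j/2}N$ for which $I^r\otimes M_j^N$ has a non-zero section. Let $Z_j\subset P$ be its zero divisor.

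If $\hat S\not\subset Z_j$, we pull this section back by $\hat\nu$. As $\hat\nu^*\cO(1)$ has negative degree, \eqref{Eq:contact} gives
\begin{equation}\label{Eq:bound}
N_B(S)\le\deg\Delta+c_1^{-1}\lambda^{j/2}\,L_j\cdot S.
\end{equation}

Let $Z_j'$ be the finite union of the $g$-orbits of the $g$-periodic components of $Z_j$. The class $\theta^-$ is not proportional to a rational class, so the curves orthogonal to it span a negative definite lattice and are finite in number. By Lemma~\ref{Lem:dense}, the orbit of $R$ contains a curve $S$ with $\hat S\not\subset Z_j'$ and $S\cdot\theta^->0$. The second condition gives $n(g^iS)\to\infty$ and $[g^iS]/n(g^iS)\to\theta$.

The first condition gives $g^i\hat S\not\subset Z_j$ for infinitely many $i>0$. Otherwise the closure of $\bigcup_{i\ge i_0}g^i\hat S$ would lie in $Z_j$ for some $i_0$. Its two-dimensional components would be permuted by $g$, forcing $\hat S\subset Z_j'$.

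Since $L_j\cdot\theta=\lambda^{-j}h\cdot\theta$, along these $i$ the inequality \eqref{Eq:bound} yields
\[
\limsup_i\frac{N_B(g^iS)}{n(g^iS)}\le c_1^{-1}\lambda^{-j/2}\,h\cdot\theta.
\]
Now let $j\to\infty$ and take a diagonal sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:orbit}]
For each of the covers choose a smooth projective model $\psi:Y\to X$, with ramification divisor $K_Y\ge0$. By (K1) and purity of the branch locus, $\psi_*K_Y\ne0$. By Lemma~\ref{Lem:limit} there is an attracting class $\theta$ with $\theta\cdot\psi_*K_Y>0$ for all the covers.

Choose a reduced curve $B$ that contains the branch curves and is singular at every point to which some $\psi$ contracts a curve. The assumption on the degrees excludes inseparable residue extensions. Hence every component of $K_Y$ has multiplicity $\ge2$ in $\psi^*B$. Fix $c$ with $K_Y\le c\,\psi^*B$, and let $(S_i)$ be given by Proposition~\ref{Prop:transversal}.

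Suppose that infinitely many $S_i$ lift to curves $S_i'$ on the same $Y$. A point $z\in\P^1$ mapping to $K_Y$ has $e_z\ge2$, so
\begin{equation}\label{Eq:ram}
K_Y\cdot S_i'\le2c\,N_B(S_i)=o(n(S_i)).
\end{equation}
As $\psi^*H$ is big, the classes $[S_i']/n(S_i)$ are bounded. A limit point $\theta'$ is nef, because the curves are distinct, and $\psi_*\theta'=\theta$. Then $\theta'\cdot\psi^*\theta=\theta^2=0$. By the Hodge index theorem, $\theta'$ is a positive multiple of $\psi^*\theta$. This gives $K_Y\cdot\theta'>0$, contradicting \eqref{Eq:ram}.
\end{proof}

\section{Balanced reductions}\label{Sec:red}

To lift curves we need the polarisation to be close to the midpoint of two totally irrational classes.

\begin{definition}
Put $\delta=1/(8d)$. A polarised K3 surface $(X,H)$ is \emph{balanced} if it has totally irrational classes $\theta_1,\theta_2$ with
\begin{equation}\label{Eq:balanced}
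\left|\tfrac12(\theta_1+\theta_2)-H\right|<\delta\sqrt d.
\end{equation}
\end{definition}

\subsection{Large discriminants}

The next result is in the spirit of Nikulin's finiteness theorems \cite{Nik}. Its proof is a hyperplane avoidance argument of the kind used in Schmidt games \cite{Sch}.

\begin{proposition}\label{Prop:disc}
For each $d$ there is a constant $D_0$ such that every polarised K3 surface $(X,H)$ with $H^2=d$, $\rho\ge3$ and $|\disc\NS(X)|>D_0$ is balanced.
\end{proposition}

\begin{proof}
For $x\in\mathbb H$, let $\langle\ ,\ \rangle$ be minus the intersection form on $x^\perp$, and $|\cdot|$ the associated norm. Write a root as $r=ax+r'$ with $r'\in x^\perp$, so that $|r'|^2=a^2+2$. For a unit vector $u\in x^\perp$ and $y=x\cosh t+u\sinh t$, we have
\begin{equation}\label{Eq:move}
r\cdot y=a\cosh t-\langle r',u\rangle\sinh t.
\end{equation}
For $a>0$ and $t\ge0$, this is at least $ae^{-t}-a^{-1}\sinh t$. We use two observations.
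\begin{enumerate}[label=(\alph*)]
\item Given $M$, if the discriminant is large enough then for every $x$ the roots with $|r\cdot x|\le M$ span a proper subspace. For $x=H/\sqrt d$, this remains true after adjoining $H$. Indeed, these vectors have bounded length for the positive definite form $a^2+|r'|^2$, and Hadamard's inequality applies.
\item There is an absolute constant $0<\eta<\pi/4$ with the following property. Given unit vectors $u^0,w_1,w_2$ in a Euclidean space of dimension $\ge2$ and reals $b_1,b_2$, some unit vector $u$ within angle $\pi/4$ of $u^0$ satisfies $|\langle u,w_i\rangle-b_i|\ge\eta$ for $i=1,2$. To see this, use twice that $\langle\,\cdot\,,w_i\rangle$ varies by at least $1-\cos\alpha$ on a cap of radius $\alpha$.
\end{enumerate}
Put $\kappa=\eta^2/8$ and fix $c>0$ with $c^2\ge2/\kappa$. Call $x$ \emph{deep} if $r\cdot x\ge c$ for all positive roots $r$. Deep points are nef. A half-space of $\mathbb H$ at distance $t$ from a point is seen from that point as a cap of angular radius $\alpha(t)$, and $\alpha(t)\to0$. Fix $t$ with $\cosh t\ge2/\kappa$ and $\alpha(t)<\eta$.

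\emph{Claim.} Let $x$ be deep, $u^0\in x^\perp$ a unit vector, and $0\ne e\in\NS(X)$. There is a unit vector $u$ within angle $\pi/4$ of $u^0$ such that $y=x\cosh t+u\sinh t$ is deep, and $e\cdot(x+u')\ne0$ for all unit vectors $u'$ within angle $\alpha(t)$ of $u$.

By \eqref{Eq:move}, there is $M=M(c,t)$ such that the roots with $a>M$ satisfy $r\cdot y\ge c$ for every $u$. By (a), the remaining positive roots, if any, are orthogonal to a vector $b_1x+w_1$ with $|w_1|=1$. For them $\langle r',w_1\rangle=ab_1$, so $|b_1|\le|r'|/a$ and
\[
\bigl|\langle r'/|r'|,w_1\rangle-b_1\bigr|\le|r'|/a-1\le c^{-2}\le\eta/2.
\]
Scale $e$ to $b_2x+w_2$ with $|w_2|=1$; if $e$ is proportional to $x$, it imposes no condition. Choose $u$ by (b). The assertion on $e$ follows. Moreover $u$ has distance $\ge\eta/2$ from $r'/|r'|$, so that $\langle r',u\rangle\le(1-\kappa)|r'|$. Hence $r\cdot y\ge(a\kappa-1/a)\cosh t\ge c$, and the claim holds.

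Now fix $t_0$ with $\cosh t_0\ge c\sqrt d$ and $\alpha(t_0)<\delta$. By (a), there is a unit vector $v\in H^\perp$ orthogonal to all roots with $0<r\cdot H/\sqrt d\le M(c,t_0)$. By \eqref{Eq:move}, the point
\[
x_0=(H/\sqrt d)\cosh t_0+v\sinh t_0
\]
is deep. Put $x_{-1}=H/\sqrt d$, and enumerate $\NS(X)\setminus\{0\}$ as $e_0,e_1,\dots$. Obtain $x_{i+1}$ from $x_i$ by the claim, with $e=e_i$ and with $u^0$ continuing the geodesic from $x_{i-1}$ to $x_i$.

Let $\mathcal H_i$ be the half-space not containing $x_{i-1}$ whose boundary meets this geodesic orthogonally at $x_i$. Since $\pi/4+\alpha(t)<\pi/2$, the $\mathcal H_i$ are nested, and consecutive boundaries are a definite distance apart. So the $x_i$ tend to a nef class $\theta_1$ with $\theta_1^2=0$, whose ray lies in the closure of every $\mathcal H_i$. Viewing it from $x_i$ shows that $\theta_1\cdot e_i\ne0$. Viewing it from $x_{-1}$ shows that $|\theta_1-H-\sqrt d\,v|<\delta\sqrt d$. The same construction with $-v$ gives $\theta_2$.
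\end{proof}

\subsection{Choice of the prime}

Let $X$ be a K3 surface over a number field. Let $T$ be its rational transcendental Hodge structure and $E=\operatorname{End}(T)$. We recall the following theorems.
\begin{enumerate}[label=(\roman*)]
\item There are infinitely many primes $\mathfrak p$ of good reduction with $\rho(X_{\mathfrak p})>\rho(X)$. This is due to Tayou \cite{Tay}, extending \cite{SSTT}.
\item If $E$ is totally real and $\dim_ET$ is odd, then $\rho(X_{\mathfrak p})\ge\rho(X)+[E:\Q]$ for almost all $\mathfrak p$ \cite[Thm.~1]{Cha}.
\item If $E=\Q$, the image of Galois in $O(T\otimes\Q_\ell)$ is open, by the Mumford--Tate conjecture for K3 surfaces \cite{Tan,Zar}.
\item The Tate conjecture holds for K3 surfaces over finite fields of odd characteristic \cite{MP}.
\end{enumerate}

\begin{proposition}\label{Prop:primes}
Every polarised K3 surface $(X,H)$ over a number field has infinitely many primes of good reduction at which the geometric special fibre is balanced.
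\end{proposition}

\begin{proof}
Suppose first that infinitely many $\mathfrak p$ satisfy $\rho(X_{\mathfrak p})\ge3$ and $\rho(X_{\mathfrak p})>\rho(X)$. If $|\disc\NS(X_{\mathfrak p})|\le D_0$, then by Minkowski's theorem the definite integral lattice $H^\perp$ is spanned over $\Q$ by vectors of bounded norm. After adding a bounded multiple of $H$, these become effective by Riemann--Roch. So $\NS(X_{\mathfrak p})_\Q$ is spanned by effective divisors with finitely many possible Hilbert polynomials. The corresponding relative Hilbert scheme is of finite type, and is therefore flat above almost all $\mathfrak p$. For such $\mathfrak p$ the divisors lift to characteristic $0$, and the Picard number does not jump. Hence almost all of our primes have discriminant exceeding $D_0$, and Proposition~\ref{Prop:disc} applies.

In the remaining case $\rho(X)=1$, by (i). As $\dim T=21$ is odd, $E$ is totally real, and (ii) gives $E=\Q$. Let $h$ be the ample generator of the geometric N\'eron--Severi group. Choose an odd prime $\ell$ modulo which $-2h^2$ is a non-residue. Then
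\[
H^2(X_{\overline\Q},\Z_\ell(1))=\Z_\ell h\oplus T_\ell,
\]
with $T_\ell$ unimodular of rank $21$. Choose $v\in T_\ell$ with $v^2=\ell$, and let $M$ be a common multiple of the orders of the roots of unity of degree $\le21$ over $\Q_\ell$.

By (iii), the image of Galois contains a Zariski dense subgroup of $SO(v^\perp)$. As $v^\perp$ has even rank, it contains an element $\gamma$ such that the fixed space of $\gamma^M$ in $T_\ell\otimes\Q_\ell$ is exactly $\Q_\ell v$. If $\gamma'\in SO(T_\ell)$ is close to $\gamma$, then the fixed space of $\gamma'^M$ is still a line, since the rank is odd. This line is spanned by a vector $v'\equiv v\pmod{\ell^2}$.

By Chebotarev's theorem, infinitely many $\mathfrak p$ have such a Frobenius element. By (iv), $\NS(X_{\mathfrak p})$ is then a lattice of rank $2$ inside $\Z_\ell h\oplus\Z_\ell v'$. It represents neither $-2$ nor, non-trivially, $0$. So the nef cone is the closed positive cone, and its two boundary classes are totally irrational, with midpoint $H$.
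\end{proof}

\section{Lifting rational curves}\label{Sec:lift}

Let $W=W(\Fp)$. We fix a polarised K3 surface $(\cX,H)$ over $W$, with $p\nmid6d$, whose special fibre $(X,H)$ is balanced. A rational curve on $X$ is \emph{admissible} if it is smooth or if $\rho(X)<22$.

\begin{lemma}\label{Lem:generators}
Let $D\in\NS(X)_\R$ satisfy $D^2>0$ and $D\cdot H>0$. There are finitely many admissible curves that generate a subgroup of $\NS(X)$ of finite index prime to $p$, and span a cone with $D$ in its interior.
\end{lemma}

\begin{proof}
If $\rho<22$, this follows from (K3). Let $\rho=22$. By (K5), $\NS(X)\otimes\Z_\ell$ contains a hyperbolic plane for $\ell\ne p$, and the intersection form has rank $\ge2$ modulo $p$. Thus $x^2=-2$ is soluble over every $\Z_\ell$. As $p\geq 5$, its solutions over $\Z_p$ span $\NS(X)/p$. By strong approximation for indefinite quadrics in at least four variables \cite[Ch.~9, Thm.~1.5]{Cas}, the roots span $\NS(X)/p$. We conclude by (K2) and (K4).
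\end{proof}

\begin{proposition}\label{Prop:tree}
Let $R\subset X$ be an admissible curve. There is a stable map $f:T\to X$ of genus $0$ such that:
\begin{enumerate}[label=(\roman*)]
\item each component of $T$ maps birationally onto an admissible curve, and $R$ is one of these curves;
\item adjacent components have distinct images, and their branches at the node are immersed and transversal;
\item $f_*[T]=mH$ with $p\nmid m$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:limit}, there are attracting classes $\theta_1,\theta_2$ satisfying \eqref{Eq:balanced}. Put
\[
\Theta=\tfrac12(\theta_1+\theta_2)=H+w,\qquad D=H-(1-\delta)\Theta=\delta H-(1-\delta)w.
\]
Since $|w|<\delta\sqrt d$, we have $D^2>0$, $D\cdot H=1/8$ and $\theta_1\cdot\theta_2=2\Theta^2>0$. An integral curve $C$ has $C^2\ge-2$, so the Cauchy--Schwarz inequality in $H^\perp$ gives
\begin{equation}\label{Eq:half}
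\Theta\cdot C\ge H\cdot C-\delta\sqrt{(H\cdot C)^2+2d}\ge\tfrac12.
\end{equation}

Choose distinct curves $C_1=R,C_2,\dots,C_s$ as in Lemma~\ref{Lem:generators}. Let $\Lambda\subset\NS(X)$ be the subgroup generated by all admissible curves, and $e$ its index. After adding finitely many curves, we may assume that the $C_j$ generate $\Lambda$. Put $B=\sum C_j$.

Apply Proposition~\ref{Prop:transversal} first to $(\theta_1,B)$ to choose a curve $S_1$, and then to $(\theta_2,B+S_1)$ to choose a curve $S_2$. Both lie in the orbit of $R$ and are admissible. Put $n_i=n(S_i)$. We write $o(1)$ for quantities that become arbitrarily small when $S_1$, and then $S_2$, is taken far enough along its sequence.

Let $a=\lfloor n_2/n_1\rfloor$, so that $an_1=n_2(1+o(1))$. Since $\theta_1\cdot\theta_2>0$, the normalisation of $S_2$ has more than $a$ simple points above $S_1$. Attach a copy of the normalisation of $S_1$ at each of $a$ such points. The resulting tree $T'$ has class $2n_2(\Theta+o(1))$. By \eqref{Eq:half}, the number of simple points above $C_j$ on the components of $T'$ is
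\begin{equation}\label{Eq:room}
2n_2(\Theta\cdot C_j+o(1))\ge n_2/2.
\end{equation}
None of these is a node of $T'$, since the nodes map outside $B$.

Choose a multiple $m$ of $e$, prime to $p$ and within $2e$ of $2n_2/(1-\delta)$. The class
\[
\beta=mH-[S_2]-a[S_1]=m(D+o(1))
\]
lies in $\Lambda$. As $D$ is interior to the cone of the $C_j$, we can write $\beta=\sum\beta_j[C_j]$ with all $\beta_j$ at least a fixed positive multiple of $m$. Rounding down the $\beta_j$ leaves a bounded element of $\Lambda$, which is a bounded integral combination of the $C_j$. Hence $\beta=\sum b_j[C_j]$ with positive integers $b_j$. Since $\delta\le1/16$,
\[
b_j\le H\cdot\beta=m(1/8+o(1))<n_2/3.
\]
By \eqref{Eq:room}, we can attach $b_j$ copies of the normalisation of $C_j$ at distinct simple points of $T'$, for each $j$. This gives $T$.
\end{proof}

\begin{proposition}\label{Prop:lift}
The map $f$ is the special fibre of a stable map $\mathcal T\to\cX_{\cO}$ over the ring of integers $\cO$ of a finite extension of $W[1/p]$.
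\end{proposition}

\begin{proof}
We first check that $f$ is isolated among stable maps to $X$. If $\rho=22$, then $f$ is unramified, with normal bundle $\omega_T$, and $H^0(T,\omega_T)=0$. If $\rho<22$, then $X$ is not uniruled, so the image is constant in any connected family containing $f$. A node joining components with distinct images cannot be smoothed in such a family. Each component therefore remains the normalisation of a fixed curve, and the nodes map to a fixed finite set. So $f$ is isolated in this case too.

The rest is the argument of \cite{BHT,LL}. Let $A_0=W[[t_1,\dots,t_{20}]]$ be the deformation ring of $X$. Since $p\nmid H^2$, the class of $H$ in $H^1(X,\Omega_X)$ is non-zero. The deformation ring $A_H$ of $(X,H)$ is thus a regular quotient of $A_0$ of dimension $20$ \cite{Del}.

Let $A$ be the versal deformation ring of the pair $(X,f)$. Genus $0$ stable maps to $X$ have virtual dimension $\chi(f^*T_X)-3=-1$, so $\dim A\ge\dim A_0-1=20$. As $f$ is isolated, $A$ is finite over $A_0$.

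On any deformation of $(X,f)$, the determinant of the direct image of the structure sheaf of the curve is a line bundle extending $mH$. As $p\nmid m$, the bundle $H$ extends as well. Hence $A_0\to A$ factors through $A_H$, and $\Spec A\to\Spec A_H$ is finite and, by dimension, surjective. The $W$-point given by $(\cX,H)$ therefore lifts to an $\cO$-point of $\Spec A$. Grothendieck's existence theorem algebraises the resulting formal stable map.
\end{proof}

\section{The Hilbert Property over function fields}\label{Sec:main}

\begin{proof}[Proof of Theorem~\ref{Thm:curves}]
We may assume that $Y$ is normal and Galois over $X$, with group $G$. Let $Y_1,\dots,Y_q$ be its quotients by the proper subgroups of $G$. A curve outside the branch locus lifts to the quotient of $Y$ by the stabiliser of a component of its preimage. It therefore suffices to find, for each proper closed subset $Z\subset X$, a rational curve $C\not\subset Z$ that lifts to no $Y_i$.

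Spread out $X$, a polarisation $H$, the set $Z$ and the covers $Y_i$ over a finitely generated subring $\mathcal A\subset k$ that is smooth over $\Z$. After localising, we may assume that on every geometric fibre $Z$ is a proper subset and the $Y_i$ are covers of the same degrees as before. Apply Proposition~\ref{Prop:primes} to a fibre over a number field. We obtain a point $s\in(\Spec\mathcal A)(\Fp)$, with $p>|G|$ and $p\nmid6d$, whose fibre $X_s$ is balanced.

By Lemma~\ref{Lem:generators} and Theorem~\ref{Thm:orbit}, there is an admissible curve $R\subset X_s$, not contained in $Z_s$, that lifts to no $Y_{i,s}$.

Lift $s$ to a homomorphism $\mathcal A\to W(\Fp)$ that sends a system of \'etale coordinates to algebraically independent elements. This homomorphism is injective. Propositions~\ref{Prop:tree} and~\ref{Prop:lift} give a finite stable map $\mathcal T\to\cX_\cO$ whose special fibre has a component mapping birationally onto $R$. Let $\xi$ be the generic point of this component. The curve $\mathcal T$ is smooth over $\cO$ at $\xi$. Thus $\cO_{\mathcal T,\xi}$ is a discrete valuation ring, and remains one after any finite extension of $\cO$. Its fraction field is the function field of a component of the generic fibre. The image $C$ of that component is a rational curve, and $C\not\subset Z$ because $R\not\subset Z_s$.

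Suppose that $C$ lifts geometrically to $Y_i$. After enlarging $\cO$, the generic point of $\Spec\cO_{\mathcal T,\xi}$ lifts to $Y_i$. As the cover is finite over $\cX_\cO$, the lift extends to $\xi$. Then $R$ lifts to $Y_{i,s}$, a contradiction.

Finally, rational curves on a K3 surface in characteristic $0$ do not move. So $C$ is defined over the algebraic closure of the fraction field of $\mathcal A$, which embeds in $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:HP}]
Write $F=k(V)$ with $V$ smooth. Let $Z\subset X_F$ be a proper closed subset, and let $Y_i\to X_F$ be finitely many normal covers of degree $\ge2$. If $Y_i$ is not geometrically integral then $Y_i(F)$ is empty, so we discard it.

Spread the remaining covers out to finite \'etale covers of a dense open subset $U\subset X\times V$ whose generic fibre is disjoint from $Z$. For a general $v\in V(k)$, their restrictions to $U_v$ are irreducible. Apply Theorem~\ref{Thm:curves} to a cover of $X$ dominating all these restrictions. We obtain a non-constant map $\nu:\P^1\to X$, meeting $U_v$, along which they all remain connected.

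It follows that the covers of $U$ remain connected over the smooth connected variety $(\nu\times\mathrm{id})^{-1}(U)$. They thus define irreducible covers of $\P^1_F$ of degree $\ge2$. The field $F$ is Hilbertian \cite{FJ}, so some $x\in\P^1(F)$ with $\nu(x)\in U_F$ lifts to none of them. The point $\nu(x)\in X(F)$ lies outside the given thin set.
\end{proof}

\begin{thebibliography}{SSTT}
\bibitem[Art]{Art} M. Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 7 (1974).
\bibitem[BHT]{BHT} F. Bogomolov, B. Hassett, Yu. Tschinkel, \emph{Constructing rational curves on K3 surfaces}, Duke Math. J. 157 (2011).
\bibitem[BT]{BT} F. Bogomolov, Yu. Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. 4 (2000).
\bibitem[Cas]{Cas} J. W. S. Cassels, \emph{Rational Quadratic Forms}, Academic Press, 1978.
\bibitem[Cha]{Cha} F. Charles, \emph{On the Picard number of K3 surfaces over number fields}, Algebra Number Theory 8 (2014).
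\bibitem[CGL]{CGL} X. Chen, F. Gounelas, C. Liedtke, \emph{Curves on K3 surfaces}, Duke Math. J. 171 (2022).
\bibitem[CZ]{CZ} P. Corvaja, U. Zannier, \emph{On the Hilbert property and the fundamental group of algebraic varieties}, Math. Z. 286 (2017).
\bibitem[Del]{Del} P. Deligne, \emph{Rel\`evement des surfaces K3 en caract\'eristique nulle}, in: Lecture Notes in Math. 868, Springer, 1981.
\bibitem[Dem]{Dem} J. Demeio, \emph{Elliptic fibrations and the Hilbert property}, Int. Math. Res. Not. (2021).
\bibitem[DGC]{DGC} J. Demeio, D. Gvirtz-Chen, \emph{Galois realisations of $\mathrm{PSL}_2(\mathbb F_{p^2})$ via non-unirational Hilbert Irreducibility}, arXiv preprint, 2025.
\bibitem[FJ]{FJ} M. Fried, M. Jarden, \emph{Field Arithmetic}, 4th ed., Springer, 2023.
\bibitem[GCM]{GCM} D. Gvirtz-Chen, G. Mezzedimi, \emph{Non-thin rational points for elliptic K3 surfaces}, arXiv preprint, 2024.
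\bibitem[Huy]{Huy} D. Huybrechts, \emph{Lectures on K3 Surfaces}, Cambridge University Press, 2016.
\bibitem[Kov]{Kov} S. Kov\'acs, \emph{The cone of curves of K3 surfaces revisited}, in: Birational Geometry, Rational Curves, and Arithmetic, Springer, 2013.
\bibitem[LL]{LL} J. Li, C. Liedtke, \emph{Rational curves on K3 surfaces}, Invent. Math. 188 (2012).
\bibitem[LM]{LM} M. Lieblich, D. Maulik, \emph{A note on the cone conjecture for K3 surfaces in positive characteristic}, Math. Res. Lett. 25 (2018).
\bibitem[MP]{MP} K. Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015).
\bibitem[McQ]{McQ} M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998).
\bibitem[Nik]{Nik} V. Nikulin, \emph{Elliptic fibrations on K3 surfaces}, Proc. Edinb. Math. Soc. 57 (2014).
\bibitem[Sch]{Sch} W. M. Schmidt, \emph{On badly approximable numbers and certain games}, Trans. Amer. Math. Soc. 123 (1966).
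\bibitem[SSTT]{SSTT} A. N. Shankar, A. Shankar, Y. Tang, S. Tayou, \emph{Exceptional jumps of Picard ranks of reductions of K3 surfaces over number fields}, Forum Math. Pi 10 (2022).
\bibitem[Shi]{Shi} T. Shioda, \emph{An example of unirational surfaces in characteristic $p$}, Math. Ann. 211 (1974).
\bibitem[Tan]{Tan} S. Tankeev, \emph{Surfaces of K3 type over number fields and the Mumford--Tate conjecture II}, Izv. Math. 59 (1995).
\bibitem[Tay]{Tay} S. Tayou, \emph{Picard rank jumps for K3 surfaces with bad reduction}, Algebra Number Theory 19 (2025).
\bibitem[Xu]{Xu} Z. Xu, \emph{Potential Hilbert property for generalized Kummer varieties}, arXiv:2612.39125.
\bibitem[Yam]{Yam} K. Yamanoi, \emph{Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties}, Forum Math. 16 (2004).
\bibitem[Zar]{Zar} Yu. Zarhin, \emph{Hodge groups of K3 surfaces}, J. Reine Angew. Math. 341 (1983).
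\end{thebibliography}
\end{document}
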